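\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\curl}{\nabla\times}
\newcommand{\one}{\mathbf 1}

\title{Thin Vortex Tubes in the 3d Navier--Stokes Equations\\ at Arbitrary Reynolds Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study smooth, finite energy solutions of the 3d Navier--Stokes equations whose initial vorticity fills a tube of radius $\eps$ around a closed curve and has circulation $\alpha$. Unless $\alpha$ is small, the standard theory gives a lifespan of order $\eps^2$. We show that, for every $\alpha$ and every embedded $C^1$ curve, the solution stays smooth and concentrated near the curve up to a time independent of $\eps$. The core may have any profile that varies slowly along the tube. As $\eps\to0$ the solution converges to a filament solution that depends only on $\alpha$ and the curve. For smooth curves and small times, this filament moves by the cut-off Biot--Savart law with Saffman's constant, whose leading term is the binormal velocity of Da Rios. The proof applies the compactness/rigidity argument of Bedrossian and Golding to the linearized equation, where the regularity along the filament that they assume is available for free.
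\end{abstract}

\tableofcontents

\section{Introduction}

We study the vorticity equation for an incompressible fluid of unit viscosity in $\R^3$,
\begin{equation}\label{NS}
\partial_t\omega-\Delta\omega=\curl(u\times\omega),\qquad
u(x)=u[\omega](x):=\frac1{4\pi}\int_{\R^3}\frac{\omega(y)\times(x-y)}{|x-y|^3}\,dy .
\end{equation}
A \emph{vortex tube} is a smooth initial vorticity supported within distance $\eps$ of a closed oriented curve $\Gamma$, with flux $\alpha$ through its cross-sections. Its Reynolds number is $|\alpha|$. As $\eps\to0$, the tube converges weakly to the \emph{vortex filament} $\alpha\delta_\Gamma$, where $\langle\delta_\Gamma,\varphi\rangle=\oint_\Gamma\varphi\cdot dx$. We work with the integral form of \eqref{NS},
\begin{equation}\label{mild}
\omega(t)=e^{t\Delta}\omega_0+B(\omega,\omega)(t),\qquad
B(\omega_1,\omega_2)(t):=\int_0^t\curl e^{(t-s)\Delta}\big(u[\omega_1]\times\omega_2\big)(s)\,ds .
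\end{equation}

The classical description of a thin tube has three parts. The tube persists for a time that does not depend on $\eps$. Its core forgets the initial profile and becomes a Gaussian of width $\sqrt t$. Its axis moves with the Biot--Savart velocity of the curve, cut off at the scale of the core. The leading term of this velocity is the binormal law of Da Rios \cite{DR}. The next term was computed formally by Saffman \cite{Sa} for rings and by Callegari and Ting \cite{CT} for general curves. Already the first part is a regularity statement for large data: the velocity has size $\eps^{-1}$, so local existence covers only times of order $\eps^2$.

Rigorous results are available when $\alpha$ is small or the flow is symmetric. Giga and Miyakawa \cite{GiM} solved \eqref{mild} for small data in the critical Morrey space $M^{3/2}$, which contains tubes and filaments. Fontelos and Vega \cite{FV} derived the law of motion of a smooth closed filament for small $\alpha$. Rings of any circulation were treated by Feng and \v Sver\'ak \cite{FS} and by Gallay and \v Sver\'ak \cite{GS1,GS2}, and helical filaments by Gancedo and Hidalgo-Torn\'e \cite{GH}. For the Euler equations, Jerrard and Seis \cite{JS} obtained the binormal law under the assumption that the vorticity stays concentrated.

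The closest earlier result is due to Bedrossian, Germain and Harrop-Griffiths \cite{BGH}. For every $\alpha$ and every smooth embedded $\Gamma$, they constructed a solution with the singular datum $\alpha\delta_\Gamma$, unique in a perturbative class. A smooth tube stays at distance at least of order $|\alpha|$ from $\alpha\delta_\Gamma$ in $M^{3/2}$, however thin it is, so it is not a small perturbation of this datum. To our knowledge it has remained open, for large $\alpha$ and without symmetry, whether thin tubes have a uniform lifespan, whether they select a single filament solution, and whether that solution obeys the classical law of motion. We answer all three questions affirmatively.

Our method comes from the work of Bedrossian and Golding \cite{BG} on uniqueness for the straight filament, which extends a planar argument of Gallagher and Gallay \cite{GG}. They zoom in at $t=0$ and assume a bound on the derivative along the filament. Every limit is then two-dimensional, and is identified by the rigidity theorem of Gallay and Wayne \cite{GW}. We observe that for the \emph{linearized} equation this bound costs nothing, because one can convolve the solution along the filament. The result is a Liouville theorem, and a second zoom turns it into a linear estimate around any curve that is nearly straight at small scales. No straightening of the curve is needed, which is why $C^1$ regularity suffices.

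\section{Main results}

\subsection{Preliminaries}

Let $\gamma:\R/\ell\Z\to\R^3$ be a Lipschitz arclength parametrization of $\Gamma$. We write $|s-s'|$ for the distance in $\R/\ell\Z$ and $d(x)=\operatorname{dist}(x,\Gamma)$.

\begin{definition}
The curve is \emph{$\Lambda$-chord-arc} if $|\gamma(s)-\gamma(s')|\ge|s-s'|/\Lambda$ for all $s,s'$. For $0<\delta\le\frac12$, the pair $(\Gamma,T)$ is \emph{$\delta$-flat} if $|\gamma'(s)-\gamma'(s')|\le\delta$ for a.e.\ $s,s'$ with $|s-s'|\le\sqrt T/\delta$.
\end{definition}

Flatness forces $\ell\ge\sqrt T/\delta$, and it persists when $T$ decreases. An embedded $C^1$ curve is chord-arc, and for any $\delta$ the pair $(\Gamma,T)$ is $\delta$-flat once $T$ is small. The same holds for an embedded polygon whose turning angles are at most $\delta$.

Let $P_t$ be the heat kernel of $\R^3$, and set
\[
H_\tau(x)=\int P_\tau(x-\gamma(s))\,ds,\qquad \omega^g(t)=\alpha e^{t\Delta}\delta_\Gamma,\qquad u^g=u[\omega^g].
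\]
The weight $H_\tau$ has size $\tau^{-1}$ near $\Gamma$ and Gaussian decay at distances beyond $\sqrt\tau$. Let $X_\beta=X_\beta(T)$ be the Banach space of Borel vector fields on $\R^3\times(0,T]$ with finite norm
\[
\|w\|_\beta=\sup_{x\in\R^3,\ 0<t\le T}\frac{|w(x,t)|}{t^\beta H_{3t/2}(x)} .
\]
The norm $\|\cdot\|_0$ is invariant under the scaling of \eqref{NS}, and $\|\omega^g\|_0\le2|\alpha|$.

\begin{definition}\label{def:tube}
A divergence-free field $\omega_0\in C_c^\infty(\R^3)$ is an \emph{$(\eps,N,\eta)$-tube} around $\Gamma$ with circulation $\alpha$ if:
\begin{itemize}
\item[(i)] $\omega_0$ is supported in $\{d\le\eps\}$ and $\eps^2|\omega_0|+\eps^3|\nabla\omega_0|\le N$;
\item[(ii)] $\omega_0=\alpha\delta_\Gamma+\curl A$, where $A$ is a vector measure supported in $\{d\le\eps\}$ whose mass in each ball of radius $\eps$ is at most $N\eps^2$;
\item[(iii)] $(\Gamma,\eps^2)$ is $\eta$-flat, and $\eps^3|\gamma'(s)\cdot\nabla\omega_0(x)|\le\eta$ for a.e.\ $s$ and all $x$ with $|x-\gamma(s)|\le2\eps$.
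\end{itemize}
\end{definition}

Condition (ii) fixes the circulation, and (iii) says that the core varies slowly along the tube. For example, let $\Gamma$ be $C^1$ and let $\chi_\eps$ be any standard mollifier, not necessarily radial or positive. Then $\alpha\chi_\eps*\delta_\Gamma$ is a tube with $N$ fixed and $\eta\to0$ as $\eps\to0$. If $\Gamma$ is smooth, one may add $\curl(\eps^{-1}a(s,y/\eps))$, where $x=\gamma(s)+y$ are tubular coordinates and $a$ is any smooth field supported in $|y|\le1$. This allows cores that change sign, consist of several strands, or carry an axial jet.

\subsection{Statement of Main Results}

Throughout, $\alpha\in\R$ and $\Lambda\ge1$ are arbitrary and $\Gamma$ is $\Lambda$-chord-arc. The first result defines the limiting solution.

\begin{theorem}\label{thm1}
There are $\delta,\rho>0$, depending only on $\alpha$ and $\Lambda$, with the following property. If $(\Gamma,T)$ is $\delta$-flat, then \eqref{mild} with $\omega_0=\alpha\delta_\Gamma$ has exactly one solution $\omega^\Gamma$ on $(0,T]$ such that $\|\omega^\Gamma-\omega^g\|_0\le\rho$. It is smooth for $t>0$. If $\Gamma$ is $C^1$, then $\|\omega^\Gamma-\omega^g\|_{X_0(T')}\to0$ as $T'\to0$.
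\end{theorem}

\begin{remark}
For smooth curves, a solution with this datum was first constructed in \cite{BGH}. We do not use that construction, and we do not compare the two uniqueness classes. Theorem \ref{thm1} also covers $C^1$ curves, and regular $n$-gons with $n\ge n_0(\alpha)$.
\end{remark}

Our main result concerns smooth data.

\begin{theorem}\label{thm2}
Let $0<\theta<1$. There is $\delta=\delta(\alpha,\Lambda,\theta)>0$ such that, for every $N$, there are $\eta,C>0$ with the following property. Suppose that $(\Gamma,T)$ is $\delta$-flat, that $\eps\le\eta\sqrt T$, and that $\omega_0$ is an $(\eps,N,\eta)$-tube around $\Gamma$ with circulation $\alpha$. Then the solution $\omega^\eps$ of \eqref{NS} with datum $\omega_0$ is smooth on $[0,T]$, and
\begin{align}
|\omega^\eps(x,t)|&\le C\,H_{3t/2+\eps^2}(x), && 0\le t\le T,\label{conf}\\
|\omega^\eps(x,t)-\omega^\Gamma(x,t)|&\le C\Big(\frac{\eps}{\sqrt t}\Big)^{\theta}H_{3t/2}(x), && 8\eps^2\le t\le T.\label{rate}
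\end{align}
\end{theorem}

Taking $\theta=\frac12$ gives the following statement.

\begin{corollary}
For every embedded $C^1$ curve $\Gamma$ and every $\alpha$ there is $T=T(\alpha,\Gamma)>0$ with the following property. For any family of $(\eps,N,\eta_\eps)$-tubes of circulation $\alpha$ with $N$ fixed and $\eta_\eps\to0$, the solutions are smooth on $[0,T]$ for small $\eps$. They converge to $\omega^\Gamma$ in $L^1\cap L^\infty$ at each time in $(0,T]$.
\end{corollary}

\begin{remark}
Some form of (iii) is unavoidable. Without it, a tube could contain an arbitrary three-dimensional flow at scale $\eps$, and a uniform lifespan would amount to global regularity for large data.
\end{remark}

To state the law of motion, let $\Gamma$ be smooth and consider the cut-off Biot--Savart integral
\[
I_r(s)=\frac{\alpha}{4\pi}\int_{|\gamma(s)-\gamma(s')|\ge r}\frac{\gamma'(s')\times(\gamma(s)-\gamma(s'))}{|\gamma(s)-\gamma(s')|^3}\,ds' .
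\]
Near $s'=s$, the integrand is $|s'-s|^{-1}$ times a smooth function equal to $\frac12\gamma'\times\gamma''$ on the diagonal. Hence there is a smooth field $V_0$ such that, for all $r>0$,
\begin{equation}\label{Ir}
I_r=b\log\frac1r+V_0+O(r),\qquad b:=\frac{\alpha}{4\pi}\gamma'\times\gamma'' .
\end{equation}
With $\gamma_E$ denoting Euler's constant, we define the curve $\Gamma_t$ by
\begin{equation}\label{law}
\gamma_t=\gamma+\int_0^tV(\cdot,\tau)\,d\tau,\qquad V(s,t)=b(s)\log\frac1{c_*\sqrt t}+V_0(s),\qquad c_*=\sqrt{2e^{1-\gamma_E}} .
\end{equation}

\begin{theorem}\label{thm3}
Let $\Gamma$ be smooth and embedded, and let $\alpha\in\R$. For small $t$ and every $\varphi\in C_c^\infty(\R^3;\R^3)$,
\begin{align}
\big|\omega^\Gamma(x,t)-\alpha e^{t\Delta}\delta_{\Gamma_t}(x)\big|&\le C\sqrt t\,H_{3t/2}(x),\label{strong}\\
\Big|\int\big(\omega^\Gamma(t)-\alpha e^{t\Delta}\delta_{\Gamma_t}\big)\cdot\varphi\,dx\Big|&\le C_\varphi\,t^{3/2}\log^2t .\label{weak}
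\end{align}
\end{theorem}

\begin{remark}
A normal displacement of size $\lambda\ll\sqrt t$ changes the vorticity by a relative amount $\lambda/\sqrt t$, and changes its pairing with a test field by an amount of order $\lambda$. Thus \eqref{strong} resolves the binormal term in \eqref{law}, and \eqref{weak} resolves $c_*$ and the nonlocal term $V_0$. For a circle of radius $R$, the speed in \eqref{law} is
\[
\frac{|\alpha|}{4\pi R}\Big(\log\frac{4R}{\sqrt t}-\log c_*\Big),\qquad \log c_*=0.5579\ldots,
\]
which is Saffman's formula \cite{Sa}. By \eqref{rate}, estimate \eqref{strong} also holds for tubes when $t\ge\eps^{2\theta/(1+\theta)}$.
\end{remark}

\begin{remark}
The Reynolds number is arbitrary but fixed. Our constants come from compactness, and we do not control them as $|\alpha|\to\infty$. For small $t$, the displacement in \eqref{law} is smaller than the core. In particular, we do not prove the vortex filament conjecture for the Euler equations.
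\end{remark}

\subsection{Conventions}
\begin{itemize}
\item Constants $c,C$ may change from line to line and may depend on $\alpha$ and $\Lambda$.
\item We write $x=(x_h,x_3)$ and $w=(w_h,w_3)$.
\item The \emph{axis} is the line $\gamma(s)=se_3$, with $\ell=\infty$. For the axis, $H_\tau$ is the planar heat kernel in $x_h$ and $\omega^g$ is the Oseen vortex.
\item To \emph{rescale $t_*$ to $1$} is to replace $\omega$ by $t_*\omega(\sqrt{t_*}x,t_*t)$ and $\Gamma$ by $\Gamma/\sqrt{t_*}$.
\end{itemize}

\section{Preliminaries}

\subsection{Analysis in the Weighted Spaces}

In this subsection $\Gamma$ is $\Lambda$-chord-arc or is the axis. We use repeatedly that $P_\tau*H_{\tau'}=H_{\tau+\tau'}$.

\begin{lemma}\label{lem:H}
For $0<\tau\le\ell^2$ and $0<\lambda\le1$:
\begin{itemize}
\item[(a)] $c\tau^{-1}e^{-(d+\sqrt\tau)^2/4\tau}\le H_\tau\le C\tau^{-1}e^{-d^2/8\tau}$;
\item[(b)] $H_{\lambda\tau}\le\lambda^{-3/2}e^{-(1-\lambda)d^2/4\tau}H_\tau$;
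\item[(c)] if $|w|\le H_\tau$, then $|u[w]|\le C(\sqrt\tau+d)^{-1}$, and the region $|x-y|\ge r$ contributes at most $C/r$ to the integral defining $u[w](x)$.
\end{itemize}
\end{lemma}

\begin{proof}
The length of $\Gamma$ in a ball of radius $r$ is at most $4\Lambda r$. This gives $H_\tau\le C/\tau$ and $\int_{B(x,r)}H_\tau\le Cr$. Part (b) follows by comparing the two heat kernels, and it yields the upper bound in (a). For the lower bound, integrate over an arc of length $\sqrt\tau$ through a nearest point.

The second claim in (c) follows by summing over dyadic annuli. For the first claim take $r=(\sqrt\tau+d(x))/2$. By (a), the ball $B(x,r)$ contributes at most $Cr\tau^{-1}e^{-cr^2/\tau}\le C/r$.
\end{proof}

The next lemma bounds $B$ and shows that it is small far from the curve.

\begin{lemma}\label{lem:B}
Let $h(t)=at+h_0\le\ell^2$, with $a\in\{\frac54,\frac32\}$ and $h_0\ge0$. Suppose that $|\omega_i(t)|\le n_i(t)H_{h(t)}$ for $i=1,2$. Then
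\begin{equation}\label{volterra}
|B(\omega_1,\omega_2)(t)|\le C\,H_{h(t)}\int_0^t\frac{n_1(s)n_2(s)}{\sqrt{t-s}\,\sqrt{h(s)}}\,ds .
\end{equation}
If $n_1(s)n_2(s)\le s^\beta$ with $\beta>-\frac12$, then
\begin{equation}\label{tail}
|B(\omega_1,\omega_2)(t)|\le t^\beta\,\vartheta\big(d/\sqrt{h(t)}\big)\,H_{h(t)},
\end{equation}
where $\vartheta$ is bounded, depends only on $\Lambda$ and $\beta$, and tends to $0$ at infinity. In particular, $B$ is bounded from $X_0\times X_\beta$ and from $X_\beta\times X_0$ to $X_\beta$.
\end{lemma}

\begin{proof}
Put $\lambda=\frac9{10}$. Since $\lambda a>1$, we have $|\nabla P_\tau|\le C\tau^{-1/2}P_{\lambda a\tau}\le C\tau^{-1/2}P_{a\tau}$. By Lemma \ref{lem:H}(c),
\[
|u[\omega_1]\times\omega_2|\le Cn_1n_2\,h^{-1/2}H_h ,
\]
and \eqref{volterra} follows from $P_{a(t-s)}*H_{h(s)}=H_{h(t)}$.

Now let $R\ge1$. Where $d\ge R\sqrt h$, the velocity bound gains a factor $R^{-1}$. Where $d\le R\sqrt h$, Lemma \ref{lem:H}(a) gives $H_h\le C_RH_{\lambda h}$. Therefore
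\[
|u[\omega_1]\times\omega_2|(s)\le Cs^{\beta-1/2}\big(R^{-1}H_{h(s)}+C_RH_{\lambda h(s)}\big).
\]
We convolve the first term with $P_{a(t-s)}$ and the second with $P_{\lambda a(t-s)}$. By Lemma \ref{lem:H}(b),
\[
|B(\omega_1,\omega_2)(t)|\le Ct^\beta\big(R^{-1}+C_Re^{-cd^2/h(t)}\big)H_{h(t)} .
\]
Taking the infimum over $R$ proves \eqref{tail}.
\end{proof}

\begin{lemma}[Compactness]\label{lem:cpt}
Let $\Gamma_j$ be $\Lambda$-chord-arc curves with $\gamma_j(0)=0$, such that $(\Gamma_j,1)$ is $\delta_j$-flat and $\delta_j\to0$. After rotations, $\gamma_j'\to e_3$ in $L^\infty_{\rm loc}$, and the functions $H_\tau$ and $e^{t\Delta}\delta_{\Gamma_j}$ converge locally uniformly to those of the axis.

Suppose moreover that $\omega_1^j,\omega_2^j$ satisfy the hypotheses of \eqref{tail} on $(0,S]$, uniformly in $j$. Then the fields $B(\omega_1^j,\omega_2^j)$ are locally bounded and equicontinuous on $\R^3\times(0,S]$. If $\omega_i^j\to\omega_i$ a.e., they converge locally uniformly to $B(\omega_1,\omega_2)$. These statements also hold when every $\Gamma_j$ is the axis.
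\end{lemma}

\begin{proof}
The convergence of $\gamma_j'$ follows from flatness. That of the heat flows follows by dominated convergence, since $|\gamma_j(s)|\ge|s|/\Lambda$.

By the proof of \eqref{volterra}, the times $s\le\sigma$ and $s\ge t-\sigma$ contribute to $B$ an amount that tends to $0$ with $\sigma$, uniformly in $j$ and locally uniformly in $(x,t)$. On the remaining times, $u[\omega_1^j]\times\omega_2^j$ is uniformly bounded and the kernel is smooth. This gives equicontinuity. If $\omega_i^j\to\omega_i$ a.e., then $u[\omega_1^j]\to u[\omega_1]$ a.e.\ by Lemma \ref{lem:H}(c), and dominated convergence applies.
\end{proof}

\subsection{The Vorticity Equation on $\R^2$}

Let $G(\xi)=\frac1{4\pi}e^{-|\xi|^2/4}$, and let $v^W$ denote the planar Biot--Savart velocity of a scalar $W$. We use three published results.

\begin{theorem}[From \cite{CL,GW,GGL}]\label{thm:2d}\
\begin{itemize}
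\item[(a)] Let $v$ be the velocity of the planar Navier--Stokes flow with initial vorticity $\zeta_0\in L^1\cap L^\infty$. Bounded solutions of $\partial_tf+v\cdot\nabla f=\Delta f$ satisfy $|f(t)|\le Ce^{\lambda t\Delta}|f(0)|$ for each $\lambda>1$, where $C$ depends only on $\lambda$ and $\|\zeta_0\|_{L^1}$.
\item[(b)] A solution $\zeta\in C((0,T];L^1\cap L^\infty)$ of the planar vorticity equation that is bounded in $L^1$ and converges weakly to $\alpha\delta_0$ as $t\to0$ equals $\alpha t^{-1}G(x/\sqrt t)$.
\item[(c)] In $Y=L^2(\R^2,G^{-1}d\xi)$, the operator $\mathcal AW=v^G\cdot\nabla W+v^W\cdot\nabla G$ is skew-symmetric. The operator $\mathcal L=\Delta+\frac12\xi\cdot\nabla+1$ is self-adjoint, and $\mathcal L\le-\frac12$ on functions of mean zero.
\end{itemize}
\end{theorem}

Part (a) is due to Carlen and Loss \cite{CL}. Parts (b) and (c) are in \cite{GW}; see also \cite{GGL} for (b).

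Let $\mathcal D_N$ be the set of Lipschitz, divergence-free fields $\omega_0$ on $\R^3$ that are independent of $x_3$, are supported in $\{|x_h|\le1\}$, and satisfy $|\omega_0|+|\nabla\omega_0|\le N$ and $\int\omega_{0,3}\,dx_h=\alpha$.

\begin{lemma}\label{lem:column}
Let $\Gamma$ be the axis. Each $\omega_0\in\mathcal D_N$ generates a global solution of \eqref{mild} with $|\omega(t)|\le MH_{5t/4+1}$, where $M$ depends only on $N$. Moreover,
\begin{equation}\label{relax}
\lim_{t\to\infty}\ \sup_{\omega_0\in\mathcal D_N}\ \sup_x\frac{|\omega(x,t)-\omega^g(x,t)|}{H_{3t/2}(x)}=0 .
\end{equation}
\end{lemma}

\begin{proof}
We look for a solution independent of $x_3$. Then $\omega_3$ solves the planar vorticity equation, and $\omega_h=(\partial_2u_3,-\partial_1u_3)$ with $\partial_tu_3+u_h\cdot\nabla u_3=\Delta u_3$. The initial value of $u_3$ is supported in the unit disc and is bounded in $W^{2,\infty}$ by $CN$.

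Theorem \ref{thm:2d}(a) gives $|\omega_3|+|u_3|\le CH_{9t/8+1/2}$, and hence $|u_h|\le C(1+t)^{-1/2}$. We apply local parabolic estimates to $u_3$ at scale $\sqrt{1+t}$, up to the initial time if $t\le1$. They give
\[
|\omega_h|\le C(1+t)^{-1/2}H_{5t/4+1}.
\]
This proves the first claim, and also \eqref{relax} for the horizontal components.

Now take $t_j\to\infty$ and any data in $\mathcal D_N$, and rescale $t_j$ to $1$. The vertical components have integral $\alpha$ and are bounded by $CH_{9t/8+1/(2t_j)}$. A subsequence converges locally uniformly, for $t>0$, to a planar solution with integral $\alpha$ that is bounded by $CH_{9t/8}$. This limit has initial value $\alpha\delta_0$, so it is the Oseen vortex by Theorem \ref{thm:2d}(b). By Lemma \ref{lem:H}(b), the convergence at $t=1$ is uniform after division by $H_{3/2}$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

\subsection{Proof Sketch}

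Writing $\omega=\omega^g+w$, we must solve
\begin{equation}\label{pert}
w-\K w=F+B(w,w),\qquad \K w:=B(\omega^g,w)+B(w,\omega^g),
\end{equation}
with $F=B(\omega^g,\omega^g)$. When $\alpha$ is large, $\K$ is not small on any time interval. We invert $I-\K$ and conclude in four steps.
\begin{itemize}
\item First, on the axis, $I-\K$ has no two-dimensional kernel.
\item Second, on the axis, $I-\K$ has no kernel at all. This is the argument of \cite{BG}, applied after a convolution in $x_3$.
\item Third, a failure of uniform invertibility around flat curves would produce, after rescaling, an element of that kernel.
\item Fourth, $F$ is small for flat curves, and \eqref{pert} is solved by contraction.
\end{itemize}
The linear stability of the straight vortex was first proved in \cite{BGH}, in spaces built on the Wiener algebra in $x_3$. A similar reduction to the planar problem appears for Burgers vortices in \cite{GM}. Deriving estimates from a Liouville theorem by rescaling is a familiar device; see \cite{Si}.

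\subsection{Step 1: Planar Rigidity}

\begin{lemma}\label{lem:planar}
Let $\Gamma$ be the axis and $\beta>-\frac12$. If $w\in X_\beta(1)$ is independent of $x_3$ and $w=\K w$, then $w=0$.
\end{lemma}

\begin{proof}
The field $w$ is a curl, so it is divergence-free, and $\int w_3\,dx_h=0$. By local parabolic estimates it is smooth, and its derivatives are bounded by multiples of $H_{7t/4}$, locally uniformly in $t>0$. This justifies the computations below. The equation decouples into
\[
\partial_tw_h-\Delta w_h=w_h\cdot\nabla u^g-u^g\cdot\nabla w_h,\qquad
\partial_tw_3-\Delta w_3=-u^g\cdot\nabla w_3-v^{w_3}\cdot\nabla\omega^g_3 .
\]

Write $w_h=(\partial_2f,-\partial_1f)$ with $f$ vanishing at infinity. Then $\partial_tf+u^g\cdot\nabla f=\Delta f$, so $\|f(t)\|_{L^1}$ is nonincreasing. Integration along rays gives
\[
\|f(t)\|_{L^1}\le C\int|x_h||w_h|\,dx_h\le Ct^{\beta+1/2},
\]
which tends to $0$ with $t$. Hence $w_h=0$.

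Next set $W(\xi,\tau)=e^\tau w_3(e^{\tau/2}\xi,e^\tau)$, so that $\partial_\tau W=\mathcal LW-\alpha\mathcal AW$. Since $|W|\le Ce^{\beta\tau}e^{-|\xi|^2/6}$, we have $\|W(\tau)\|_Y\le Ce^{\beta\tau}$. By Theorem \ref{thm:2d}(c), for $\tau_0<\tau$,
\[
\|W(\tau)\|_Y\le e^{-(\tau-\tau_0)/2}\|W(\tau_0)\|_Y\le Ce^{-\tau/2}e^{(\beta+1/2)\tau_0}.
\]
Letting $\tau_0\to-\infty$ gives $w_3=0$.
\end{proof}

\subsection{Step 2: Rigidity on the Axis}

\begin{proposition}\label{prop:liouville}
Let $\Gamma$ be the axis and $\beta>-\frac12$. If $w\in X_\beta(1)$ and $w=\K w$, then $w=0$.
\end{proposition}

\begin{proof}
Both $\K$ and the weight are invariant under translations in $x_3$. So the convolution of $w$ in $x_3$ with a Schwartz function satisfies the same hypotheses. Schwartz functions with compactly supported Fourier transform contain an approximate identity. We may therefore assume that the Fourier transform of $w$ in $x_3$ is supported in some interval $[-k,k]$.

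Let $m(S)=\|w\|_{X_\beta(S)}$. Bernstein's inequality in $x_3$ gives
\begin{equation}\label{bern}
\|\partial_3w\|_{X_\beta(S)}\le Ck\,m(S),\qquad 0<S\le1 .
\end{equation}
If $m(S)=0$ for some $S>0$, then $w=0$ by \eqref{volterra} and Gr\"onwall's inequality. Otherwise, take $S_j\to0$ and points $(x_j,t_j)$ with $t_j\le S_j$ and
\[
|w(x_j,t_j)|\ge\tfrac12m(S_j)\,t_j^\beta H_{3t_j/2}(x_j).
\]
By \eqref{tail}, $|x_{j,h}|/\sqrt{t_j}$ is bounded. Define
\[
w_j(x,t)=\frac{t_j^{1-\beta}}{m(S_j)}\,w\big(\sqrt{t_j}\,x+x_{j,3}e_3,\ t_jt\big).
\]
Then $w_j=\K w_j$ and $\|w_j\|_{X_\beta(1)}\le1$. Also $|w_j(\cdot,1)|\ge c$ at some point of a fixed ball. By \eqref{bern},
\[
\|\partial_3w_j\|_{X_\beta(1)}\le Ck\sqrt{t_j}\longrightarrow0 .
\]
Lemma \ref{lem:cpt} yields a nonzero limit that solves the same equation and is independent of $x_3$. This contradicts Lemma \ref{lem:planar}.
\end{proof}

\subsection{Step 3: The Linear Estimate for Curved Filaments}

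\begin{proposition}\label{prop:linear}
For each $\beta>-\frac12$ there are $\delta_\beta,\rho_\beta,C_\beta>0$ with the following property. If $(\Gamma,T)$ is $\delta_\beta$-flat and $\|\omega_i-\omega^g\|_0\le\rho_\beta$ for $i=1,2$, then
\[
w\mapsto w-B(\omega_1,w)-B(w,\omega_2)
\]
is invertible on $X_\beta(T)$, and its inverse has norm at most $C_\beta$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:B} and a Neumann series, it suffices to treat $\omega_1=\omega_2=\omega^g$. By the method of continuity, it then suffices to prove, for small $\delta_\beta$, that
\begin{equation}\label{apriori}
\|w\|_\beta\le C\|w-\lambda\K w\|_\beta\qquad\text{for all }w\in X_\beta,\ \lambda\in[0,1].
\end{equation}
Suppose that this fails. Then there are $\delta_j$-flat pairs $(\Gamma_j,T_j)$ with $\delta_j\to0$, numbers $\lambda_j\to\lambda$, and fields $w_j$ such that
\[
\|w_j\|_\beta=1,\qquad \|w_j-\lambda_j\K w_j\|_\beta\to0 .
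\]
Choose $(x_j,t_j)$ at which $|\lambda_j\K w_j|\ge\frac12t^\beta H_{3t/2}$. By \eqref{tail}, $d(x_j)\le C\sqrt{t_j}$.

Move a point of $\Gamma_j$ nearest to $x_j$ to the origin, rescale $t_j$ to $1$, and divide $w_j$ by $t_j^\beta$. The new pairs $(\Gamma_j,1)$ are $\delta_j$-flat. By Lemma \ref{lem:cpt}, after rotations and along a subsequence, $\lambda_j\K w_j$ converges locally uniformly on $\R^3\times(0,1]$ to a nonzero field $w$. The fields $w_j$ have the same limit. A second application of Lemma \ref{lem:cpt} shows that $w\in X_\beta(1)$ and $w=\lambda\K w$ on the axis. Since $\lambda\K$ is the operator associated with the circulation $\lambda\alpha$, this contradicts Proposition \ref{prop:liouville}.
\end{proof}

\subsection{Step 4: The Nonlinear Problem}

We write $\one_{t_0}$ for the indicator function of $\{t\ge t_0\}$.

\begin{lemma}\label{lem:source}
For each $\kappa>0$ there is $\delta>0$ such that $\|B(\one_{t_0}\omega^g,\omega^g)\|_0\le\kappa$ whenever $(\Gamma,T)$ is $\delta$-flat and $0\le t_0\le T$.
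\end{lemma}

\begin{proof}
Otherwise, there are $\delta_j$-flat pairs with $\delta_j\to0$, and points $(x_j,t_j)$ at which the bound fails. By \eqref{tail}, $d(x_j)\le C_\kappa\sqrt{t_j}$. Rescaling as in the previous proof, we find that $B(\one_{t_*}\omega^g,\omega^g)\ne0$ on the axis, for some $t_*\in[0,1]$. But for the Oseen vortex $u^g\times\omega^g$ is a gradient, so this field vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $C_0$ be the constant of Proposition \ref{prop:linear} for $\beta=0$. Let $C_B$ be the norm of $B$ on $X_0\times X_0$, or any upper bound for it depending only on $\Lambda$, and put $\rho=(4C_0C_B)^{-1}$. If $\|F\|_0\le\rho/(2C_0)$, then
\[
w\mapsto(I-\K)^{-1}\big(F+B(w,w)\big)
\]
is a contraction of the closed ball of radius $\rho$ in $X_0$. So \eqref{pert} has exactly one solution in this ball, and it satisfies
\begin{equation}\label{small}
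\|w\|_0\le2C_0\|F\|_0 .
\end{equation}
By Lemma \ref{lem:source}, this applies to $F=B(\omega^g,\omega^g)$ when $\delta$ is small. The velocity is bounded for $t$ away from $0$, so the solution is smooth there.

If $\Gamma$ is $C^1$, then $(\Gamma,T')$ is arbitrarily flat for small $T'$. The last claim then follows from Lemma \ref{lem:source} and \eqref{small}.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

\subsection{Proof Sketch}

A tube is not initially close to $\omega^g$. We proceed in three steps.
\begin{itemize}
\item First, on the time scale $\eps^2$ every blow-up limit is independent of $x_3$. Planar relaxation then brings the solution close to $\omega^g$ at a time $t_0=L\eps^2$.
\item Second, the argument of the previous section continues the solution from $t_0$ to $T$.
\item Third, Proposition \ref{prop:linear} with a negative exponent shows that the initial profile is forgotten.
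\end{itemize}

\subsection{Step 1: The Initial Layer}

\begin{proposition}\label{prop:layer}
Given $N$ and $\kappa>0$, there are $L\ge8$, $M$ and $\eta>0$ with the following property. For every $(\eps,N,\eta)$-tube, equation \eqref{mild} has a solution on $[0,t_0]$, where $t_0=L\eps^2$, and
\begin{align}
|\omega(t)|&\le2MH_{5t/4+\eps^2},\qquad 0\le t\le t_0,\label{layer1}\\
|\omega(t_0)-\omega^g(t_0)|&\le\kappa H_{3t_0/2}.\label{layer2}
\end{align}
\end{proposition}

\begin{proof}
By scaling we take $\eps=1$. Put $h(t)=\frac54t+1$ and $n(t)=\sup_x|\omega(x,t)|/H_{h(t)}(x)$. Lemma \ref{lem:H} gives $|\omega_0|\le CNH_{1/2}$, and hence
\begin{equation}\label{lin}
|e^{t\Delta}\omega_0|\le Me^{-cd^2/h(t)}H_{h(t)}
\end{equation}
with $M$ depending only on $N$ and $\Lambda$. We enlarge $M$ so that it is also the constant of Lemma \ref{lem:column}. We fix $L\ge8$ so that the supremum in \eqref{relax} is at most $\kappa/2$ at $t=L$.

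By \eqref{volterra} and a contraction argument, there is $\sigma=\sigma(M)>0$ with two properties. A solution exists on $[0,\sigma]$ and satisfies $n\le2M$ there. Also, any solution with $n\le2M$ on $[0,t')$ extends to $[0,t'+\sigma]$ with $n\le3M$.

Suppose that the first assertion fails for a sequence of tubes with $\eta_j\to0$. Then there are $t_j\in[\sigma,L]$ and $x_j\in\R^3$ such that $n\le3M$ on $[0,t_j]$ and
\[
|\omega^j(x_j,t_j)|>2MH_{h(t_j)}(x_j).
\]
By \eqref{lin} and \eqref{tail}, $d(x_j)$ is bounded. Move a nearest point of $\Gamma_j$ to the origin and rotate as in Lemma \ref{lem:cpt}.

By Definition \ref{def:tube}(i), a subsequence of the data converges locally uniformly to a field $\omega_0$ supported in $\{|x_h|\le1\}$. By (iii), $\partial_3\omega_0=0$. By (ii), $\omega_0-\alpha\delta_{\rm axis}$ is the curl of a measure supported in the same cylinder. Test this identity against $\chi(x_h)\psi(x_3)e_3$, where $\chi=1$ near the unit disc. The result is $\int\omega_{0,3}\,dx_h=\alpha$, so $\omega_0\in\mathcal D_N$.

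By Lemma \ref{lem:cpt}, a subsequence of the solutions converges to a solution of \eqref{mild} with datum $\omega_0$ and $n\le3M$. By \eqref{volterra} and Gr\"onwall's inequality, this limit is the solution of Lemma \ref{lem:column}. It therefore satisfies $n\le M$. Equicontinuity at $(x_j,t_j)$ now gives a contradiction, and \eqref{layer1} follows.

Suppose next that \eqref{layer2} fails at points $x_j$, again with $\eta_j\to0$. Since $h(L)\le\frac{11}8L$, estimate \eqref{layer1} and Lemma \ref{lem:H}(b) show that $d(x_j)$ is bounded. The same passage to the limit contradicts the choice of $L$.
\end{proof}

\subsection{Step 2: Continuation}

Put $\beta=-\theta/2$ and $\rho'=\min(\rho,\rho_\beta)$. Using Lemma \ref{lem:source}, we choose $\delta\le\min(\delta_0,\delta_\beta)$ so that
\[
\|B(\one_{t_0}\omega^g,\omega^g)\|_0\le\frac{\rho'}{4C_0}\qquad\text{for all }t_0\in[0,T].
\]
This choice does not involve $N$. By \eqref{small}, it gives $\|\omega^\Gamma-\omega^g\|_0\le\rho'$.

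Apply Proposition \ref{prop:layer} with $\kappa=\rho'/(8C_0)$, and decrease $\eta$ so that $t_0\le T$. Call the resulting solution $\omega^\eps$, and set
\[
F=\one_{t_0}e^{(t-t_0)\Delta}\big(\omega^\eps-\omega^g\big)(t_0)+B(\one_{t_0}\omega^g,\omega^g).
\]
The first term is bounded by $\kappa H_{t+t_0/2}\le2\kappa H_{3t/2}$, so $\|F\|_0\le\rho'/(2C_0)$. Hence \eqref{pert} has a solution $w$ with $\|w\|_0\le\rho'$. Since $F=0$ for $t<t_0$, uniqueness on shorter intervals shows that $w=0$ for $t<t_0$.

It follows that $\omega^g+w$ solves the mild equation on $[t_0,T]$ with value $\omega^\eps(t_0)$ at $t_0$. We have thus extended $\omega^\eps$ to $[0,T]$, with the bound \eqref{conf}. In particular its velocity lies in $L^\infty(0,T;L^2\cap L^\infty)$. So it is the unique smooth solution with datum $\omega_0$.

\subsection{Step 3: Convergence}

In this step, constants may also depend on $N$ and $\theta$. Set
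\[
w=\one_{t_0}(\omega^\eps-\omega^\Gamma),\qquad \omega_1=\omega^g+\one_{t_0}(\omega^\eps-\omega^g).
\]
Then $w\in X_\beta$, because $w$ vanishes for $t<t_0$. Subtracting the two mild equations gives
\begin{equation}\label{diff}
w-B(\omega_1,w)-B(w,\omega^\Gamma)=F_1:=\one_{t_0}e^{(t-t_0)\Delta}w(t_0).
\end{equation}
By Definition \ref{def:tube}(ii), $w(t_0)=\curl A_1$, where
\[
A_1=e^{t_0\Delta}A+\int_0^{t_0}e^{(t_0-s)\Delta}\big(u[\omega^\eps]\times\omega^\eps-u[\omega^\Gamma]\times\omega^\Gamma\big)(s)\,ds .
\]

To bound the first term, divide $\Gamma$ into arcs of length comparable to $\eps$. The measure $A$ has mass at most $C\eps^2$ within distance $\eps$ of each arc. Also $P_{t_0}(y+z)\le CP_{t_0+\eps^2}(y)$ for $|z|\le3\eps$. Hence $|e^{t_0\Delta}A|\le C\eps H_{t_0+\eps^2}$. By \eqref{layer1} and Lemma \ref{lem:H}(c), the integral term is bounded by $C\sqrt{t_0}\,H_{3t_0/2}$.

Thus $|A_1|\le C\eps H_{3t_0/2}$, and so $|F_1|\le C\eps(t-t_0)^{-1/2}H_{3t/2}$. We also have $|F_1|\le CH_{3t/2}$. Together these give
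\[
|F_1|\le C\frac{\eps}{\sqrt t}\,\one_{t_0}H_{3t/2},\qquad\text{and therefore}\qquad\|F_1\|_\beta\le C\eps^\theta .
\]
Proposition \ref{prop:linear}, applied to \eqref{diff}, yields $\|w\|_\beta\le C\eps^\theta$. This is \eqref{rate} for $t\ge t_0$. For $8\eps^2\le t\le t_0$, both solutions are bounded by $CH_{3t/2}$, and \eqref{rate} is immediate. Theorem \ref{thm2} is proved. \qed

\section{Proof of Theorem \ref{thm3}}

\subsection{Proof Sketch}

Constants may now depend on $\Gamma$, and $t$ is small. There are three steps.
\begin{itemize}
\item First, we expand the self-induced velocity of $\omega^g$.
\item Second, we show that $\alpha e^{t\Delta}\delta_{\Gamma_t}$ is an approximate solution, and we use Proposition \ref{prop:linear} with $\beta=\frac12$ to prove \eqref{strong}.
\item Third, the pointwise bound makes the correction negligible in the weak formulation, so that \eqref{weak} reduces to a computation with $\omega^g$. The weak formulation is used in a similar way in \cite{JS}.
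\end{itemize}
We use the first variation formula $\frac{d}{d\lambda}\big|_{\lambda=0}\delta_{\gamma+\lambda\xi}=\curl(\xi\times\delta_\Gamma)$.

\subsection{Step 1: The Self-Induced Velocity}

\begin{lemma}\label{lem:self}
At the point $\gamma(s)$ we have
\begin{align}
u^g&=b\Big(\log\frac1{\sqrt t}-1+\frac{\gamma_E}2\Big)+V_0+O(\sqrt t),\label{on1}\\
\partial_iu^g&=\frac{\alpha}{8\pi t}\,\gamma'\times e_i+O(t^{-1/2}).\label{on2}
\end{align}
Moreover, on all of $\R^3$,
\begin{equation}\label{resid}
\Big|\curl(u^g\times\omega^g)-\alpha\log\frac1{\sqrt t}\ \curl e^{t\Delta}(b\times\delta_\Gamma)\Big|\le Ct^{-1/2}H_{5t/4}.
\end{equation}
The constants are uniform over curves that are close to $\Gamma$ in $C^4$.
\end{lemma}

\begin{proof}
By Newton's theorem,
\[
u^g(x)=\alpha\int\gamma'(s)\times k_t(x-\gamma(s))\,ds,\qquad k_t(y)=\frac{y}{4\pi|y|^3}\int_{|z|\le|y|}P_t(z)\,dz .
\]
Fubini's theorem gives $u^g(\gamma(s))=\int I_{|z|}(s)P_t(z)\,dz$. Now \eqref{on1} follows from \eqref{Ir} and the identity
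\[
\int P_t(z)\log|z|\,dz=\log\sqrt t+1-\frac{\gamma_E}2 .
\]

Fix a small $s_0>0$. Where $d\ge s_0$, both terms in \eqref{resid} are bounded by $Ct^{-1}H_{9t/8}$, and Lemma \ref{lem:H}(b) suffices. Let $d(x)<s_0$. Choose coordinates in which the nearest point is $\gamma(0)=0$ and $\gamma'(0)=e_3$. Then $x\perp e_3$ and $|x|=d$. Let $\Omega$ and $U$ be the vorticity and velocity of the Oseen vortex on this axis, and put $E=t^{-1}e^{-2d^2/9t}$. By Lemma \ref{lem:H}(a), $E\le CH_{5t/4}(x)$.

For $|s|\le s_0$ we have $\gamma(s)=se_3+O(s^2)$ and $\gamma'(s)=e_3+O(s)$. Every point $y$ on the segment from $se_3$ to $\gamma(s)$ satisfies $|x-y|^2\ge d^2+s^2/2$. For $|s|\ge s_0$ we have $|x-\gamma(s)|\ge\max(d,s_0/2\Lambda)$. Applying the mean value theorem to the kernels, we obtain at $x$
\begin{gather}
|\omega^g-\Omega|+\sqrt t\,|\nabla(\omega^g-\Omega)|\le C\sqrt t\,E,\label{e1}\\
\big|\alpha\curl e^{t\Delta}(b\times\delta_\Gamma)+b(0)\cdot\nabla\Omega\big|\le CE.\label{e2}
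\end{gather}
Since $|\nabla^mk_t(y)|\le C(t+|y|^2)^{-1-m/2}$, the same argument gives
\begin{equation}\label{e3}
|\nabla(u^g-U)|\le C+C\int_{-s_0}^{s_0}\Big(\frac{|s|}{(t+s^2)^{3/2}}+\frac{s^2}{(t+s^2)^2}\Big)ds\le Ct^{-1/2}
\end{equation}
on the segment from $0$ to $x$. At the origin this is \eqref{on2}. Integrating \eqref{e3} along the segment, and using \eqref{on1} and $U(0)=0$, we get
\begin{equation}\label{e4}
(u^g-U)(x)=b(0)\log\frac1{\sqrt t}+O\Big(1+\frac d{\sqrt t}\Big).
\end{equation}

Finally, $\curl(u^g\times\omega^g)=\omega^g\cdot\nabla u^g-u^g\cdot\nabla\omega^g$, and this expression vanishes for $(U,\Omega)$. We have $\sqrt t|u^g|+t|\nabla u^g|\le C$. So \eqref{e1}, \eqref{e3} and \eqref{e4} give
\[
\curl(u^g\times\omega^g)(x)=-\log\frac1{\sqrt t}\ b(0)\cdot\nabla\Omega(x)+O(t^{-1/2}E).
\]
Combining this with \eqref{e2} proves \eqref{resid}.
\end{proof}

\subsection{Step 2: The Pointwise Estimate}

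Put $\omega^a(t)=\alpha e^{t\Delta}\delta_{\Gamma_t}$. Since $\gamma_t-\gamma=O(t|\log t|)$ in every $C^k$, we have
\begin{equation}\label{aclose}
|\omega^a-\omega^g|\le C\sqrt t\,|\log t|\,H_{3t/2}.
\end{equation}
For the same reason, the weight $H_{5t/4}$ of $\Gamma_t$ is bounded by $CH_{3t/2}$, and the field $b$ of $\Gamma_t$ differs from that of $\Gamma$ by $O(t|\log t|)$.

The residual of $\omega^a$ in \eqref{NS} is
\[
\mathcal R=\alpha\curl e^{t\Delta}(V\times\delta_{\Gamma_t})-\curl\big(u[\omega^a]\times\omega^a\big).
\]
We apply \eqref{resid} to $\Gamma_t$. The logarithmic terms cancel, because $V-b\log(1/\sqrt t)$ is bounded. Hence $|\mathcal R|\le Ct^{-1/2}H_{3t/2}$. It follows that
\[
\omega^a=\omega^g+B(\omega^a,\omega^a)+F_2,\qquad F_2=\int_0^te^{(t-s)\Delta}\mathcal R(s)\,ds\in X_{1/2}.
\]
So $w=\omega^\Gamma-\omega^a\in X_0$ solves
\[
w-B(\omega^\Gamma,w)-B(w,\omega^a)=-F_2 .
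\]
By Theorem \ref{thm1} and \eqref{aclose}, on a short time interval Proposition \ref{prop:linear} applies to this operator both in $X_0$ and in $X_{1/2}\subset X_0$. The equation has a solution in $X_{1/2}$, and by uniqueness in $X_0$ that solution is $w$. This proves \eqref{strong}.

\subsection{Step 3: The Cut-Off Constant}

Write $u=u[\omega^\Gamma]$, and let $\psi$ be a smooth divergence-free field with $\|\psi\|_{C^2}\le C$. Integration by parts gives
\[
\int(u\times\omega^\Gamma)\cdot\psi\,dx=\int u_iu_j\,\partial_j\psi_i\,dx,
\]
and the same identity holds for $(u^g,\omega^g)$.

By Lemma \ref{lem:H}, the velocity of a field bounded by $H_{3t/2}$ is at most $C(\sqrt t+d)^{-1}$, and at most $Cd^{-2}$ for $d\ge1$. Its squared $L^2$ norm is therefore $O(|\log t|)$. By \eqref{strong} and \eqref{aclose}, $|\omega^\Gamma-\omega^g|\le C\sqrt t|\log t|H_{3t/2}$. Hence
\begin{equation}\label{w1}
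\int(u\times\omega^\Gamma)\cdot\psi\,dx=\int(u^g\times\omega^g)\cdot\psi\,dx+O(\sqrt t\log^2t).
\end{equation}

The integral on the right equals $\alpha\int e^{t\Delta}(\psi\times u^g)(\gamma(s))\cdot\gamma'(s)\,ds$. We expand $\psi$ to first order around $\gamma(s)$. We use the bound $|u^g|\le Ct^{-1/2}$ and the identities $e^{t\Delta}u^g(t)=u^g(2t)$ and $(y-x)_iP_t(x-y)=2t\,\partial_iP_t(x-y)$. On $\Gamma$ this gives
\[
e^{t\Delta}(\psi\times u^g)=\psi\times u^g(2t)+2t\sum_i\partial_i\psi\times\partial_iu^g(2t)+O(\sqrt t).
\]
By \eqref{on2}, the tangential component of the second term is, up to $O(\sqrt t)$,
\[
\frac\alpha{8\pi}\sum_i\partial_i\psi\cdot\big((\gamma'\times e_i)\times\gamma'\big)=\frac{\alpha}{8\pi}\big(\nabla\cdot\psi-\gamma'\cdot\partial_s\psi\big)=-\frac\alpha{8\pi}\gamma'\cdot\partial_s\psi .
\]
Its integral over $\Gamma$ is $\frac\alpha{8\pi}\int\psi\cdot\gamma''\,ds=\int\psi\cdot(\frac12b\times\gamma')\,ds$. By \eqref{on1} and the definition of $c_*$,
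\[
u^g(\gamma(s),2t)+\tfrac12b(s)=V(s,t)+O(\sqrt t).
\]
We conclude that
\begin{equation}\label{w2}
\int(u^g\times\omega^g)\cdot\psi\,dx=\alpha\int\psi\cdot(V\times\gamma')\,ds+O(\sqrt t).
\end{equation}

Now pair \eqref{mild} with $\varphi$. At each time $\tau<t$, apply \eqref{w1} and \eqref{w2} with $\psi=\curl e^{(t-\tau)\Delta}\varphi=\curl\varphi+O(t)$. Integrating in $\tau$, we obtain
\[
\int(\omega^\Gamma-\omega^g)(t)\cdot\varphi\,dx=\alpha\int(\curl\varphi)\cdot\big((\gamma_t-\gamma)\times\gamma'\big)\,ds+O(t^{3/2}\log^2t).
\]
By the first variation formula, $\int(\omega^a-\omega^g)(t)\cdot\varphi\,dx$ has the same main term, with error $O(t^2\log^2t)$. Subtracting gives \eqref{weak} and completes the proof of Theorem \ref{thm3}. \qed

\end{document}
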